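\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}[equation]{Example}
\newtheorem{para}[equation]{}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\ot}{\otimes}
\newcommand{\s}{\sigma}
\newcommand{\As}{(A,\sigma)}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\ts}{\tilde{s}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Falg}{F_{\mathrm{alg}}}
\newcommand{\Fsep}{F_{\mathrm{sep}}}
\newcommand{\Greg}{G^{\mathrm{reg}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Spec}{Spec}

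\begin{document}

\title[Springer's Theorem for involutions]{Springer's Theorem for involutions and Galois extensions of odd degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the centralizer of a generic semilinear isometry to prove that an anisotropic involution of the first kind, on a central simple algebra of any degree and index, stays anisotropic over every Galois extension of odd degree and over every separable cubic extension. We prove corresponding results for unitary involutions and for all absolutely simple algebraic groups.
\end{abstract}

\maketitle

Springer proved in \cite{Sp} that an anisotropic quadratic form stays anisotropic over every field extension of odd degree. Many theorems on quadratic forms have since been carried over to central simple algebras with involution. For example, Garibaldi and Qu\'eguiner-Mathieu \cite{GQ} completed the extension of Pfister's theorems on low-dimensional forms in $I^3$. Whether Springer's theorem carries over is a basic problem that goes back to Bayer-Fluckiger and Lenstra \cite{BL}; see \cite{ABGV} and \cite{BQ}. In this paper we solve it for all Galois extensions and all separable cubic extensions, with no restriction on the degree or the index of the algebra.

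Here is what was known. Let $\As$ be a central simple algebra with involution over $F$, and let $L/F$ have odd degree. If $\s_L$ is hyperbolic, then so is $\s$ \cite{BL}. If $\s$ is of the first kind and $A$ has index $2$, then $\s$ and $\s_L$ have the same Witt index, by Parimala, Sridharan and Suresh \cite{PSS}. A few further cases of small degree are treated in \cite{BQ}. For unitary involutions on algebras of odd index there are counterexamples \cite{PSS}, \cite{Pa}. Karpenko \cite{Ka} showed that an orthogonal involution becomes isotropic over some extension of odd degree if and only if it does so over the function field of the Severi-Brauer variety of $A$; see \cite{KZ} for the unitary analogue. As far as we know, the problem for general algebras was open even for cyclic cubic extensions.

Theorem \ref{main} below says that an involution of the first kind keeps its Witt index over $L$ whenever $L/F$ is separable and the group of its Galois closure is solvable with elementary abelian Sylow $2$-subgroups. It also covers unitary involutions, provided the exponent of $A$ is prime to the odd part of the order of that group. We do not settle the problem for arbitrary extensions of odd degree; see Remark \ref{open}.

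\smallskip
There are three sections. In the first we prove a descent theorem for hermitian forms along cyclic and dihedral extensions. As in \cite{GQ}, the stabilizer of a generic object supplies a commutative subalgebra that is stable under the involution. In the second we deduce the theorem on the Witt index. In the third we treat simple algebraic groups of all types, by a geometric form of the same argument.

For algebraic groups, the result is Theorem \ref{groups}. In any characteristic, the Tits index of an absolutely almost simple group does not change over a Galois extension whose degree avoids an explicit finite set of primes, essentially the torsion primes of the group. For instance, an anisotropic group of type $E_8$ stays anisotropic over every Galois extension of degree prime to $30$.

Several tools are borrowed. The norm of a semilinear element, and the class in $H^2$ of a torus attached to a rational conjugacy class, come from the theory of base change \cite{Ko}. The gerbe of regular elements is the group version of the one used in \cite[\S2]{Ngo}. Reducing cocycles of cyclic extensions to tori, and comparing torsors along the affine line, are familiar from work on Serre's Conjecture II and the norm principle \cite{Gi}.

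\subsection*{Global conventions}
The base field $F$ has characteristic $\ne 2$ in \S\S1--2 and arbitrary characteristic in \S3. Our terminology is that of \cite{KMRT}. We write $D$ for a division algebra with involution, finite-dimensional over its center $K$, such that $F$ is the subfield of $K$ fixed by the involution. A \emph{form} is a nonsingular $\varepsilon$-hermitian form on a finitely generated right module, for a fixed $\varepsilon=\pm1$. Every central simple algebra with involution whose center is a field is adjoint to a form over some $D$, and the \emph{Witt index} of the involution is that of the form. We put $D_L:=D\ot_F L$. This is a division algebra if $[L:F]$ is odd and prime to $\ind D$.

We use two standard facts. The first is Witt cancellation, which holds over $D_M$ for every field extension $M/F$. Indeed, if $K\ot_F M$ is a field it follows from Witt's theorem by Morita equivalence, and otherwise a form is determined by its underlying module; see \cite[Ch.~I]{Knus}. The second is the theorem of Bayer-Fluckiger and Lenstra: \emph{two forms over $D$ that become isometric over an extension of odd degree are isometric}; see \cite{BL} or \cite[6.16]{KMRT}.

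\section{Semilinear isometries and descent}

\begin{para}\label{semilinear}
Let $M/F$ be a finite Galois extension with group $\Gamma$, which acts on $D_M$ through $M$. Let $c$ be a form on a nonzero free $D_M$-module $W$. For $\gamma\in\Gamma$, a \emph{$\gamma$-isometry} of $W$ is an additive bijection $g\colon W\to W$ such that
\[
g(wd)=g(w)\,\gamma(d)\quad\text{and}\quad c(gw,gw')=\gamma\bigl(c(w,w')\bigr)
\qquad(w,w'\in W,\ d\in D_M).
\]
The algebra $B:=\End_{D_M}(W)$ is Azumaya over $K\ot_F M$, say of degree $m$. We write $*$ for its adjoint involution. Conjugation by a $\gamma$-isometry is an automorphism of $B$ that commutes with $*$ and acts on the center by $1\ot\gamma$.

We call $b\in B$ \emph{separable} if its reduced characteristic polynomial has invertible discriminant. In that case $(K\ot_F M)[b]$ is \'etale and is its own centralizer in $B$.
\end{para}

\begin{para}\label{setup}
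For the rest of this section, $n>1$ is an odd integer prime to $\ind D$, and we are in one of two cases.
\begin{itemize}
\item \emph{The cyclic case:} $\Gamma=\langle\rho\rangle$ has order $n$, and $\Gamma_0:=1$.
\item \emph{The dihedral case:} $\Gamma=\langle\rho,s\mid \rho^n=s^2=(s\rho)^2=1\rangle$, and $\Gamma_0:=\langle s\rangle$.
\end{itemize}
The fixed field $L$ of $\Gamma_0$ has degree $n$ over $F$. We call $L/F$ \emph{cyclic} or \emph{dihedral} accordingly.

We fix a form on a nonzero $D_L$-module $W_L$ and put $W:=W_L\ot_L M$. In the dihedral case, $\ts:=1\ot s$ is an $s$-isometry of $W$ with $\ts^2=1$. A \emph{rotation} of $W$ is a $\rho$-isometry $g$ which, in the dihedral case, also satisfies $(\ts g)^2=1$. The power $g^n$ of a rotation is an ordinary isometry. It is the only obstruction to making $\Gamma$ act on $W$ by means of $g$ and $\ts$. We remove it in two steps.
\end{para}

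\begin{lem}\label{generic}
Suppose that $F$ is infinite. If $W$ has a rotation, then it has a rotation $g$ such that $g^n$ is separable.
\end{lem}

\begin{proof}
Let $H$ be the Weil restriction from $M$ to $F$ of the identity component of the isometry group of $W$. Let $g$ be a rotation and let $u\in H(F)$. In the cyclic case put $g_u:=ug$. In the dihedral case put
\[
g_u:=\ts\,u\,(\ts g)\,u^{-1}=(\ts u\ts^{-1})\,(gu^{-1}g^{-1})\,g.
\]
Then $\ts g_u$ is conjugate to $\ts g$, so $g_u$ is a rotation in both cases. Moving the factors $g$ to the right, we obtain
\[
g_u^{\,n}=\Bigl(\prod_i w_i\,u^{\pm1}\,w_i^{-1}\Bigr)\,g^n .
\]
Here the $w_i$ are the $g^j$ with $0\le j<n$ in the cyclic case, and the $g^j\ts$ and $g^{j+1}$ with $0\le j<n$ in the dihedral case. So for each $\gamma\in\Gamma$, exactly one $w_i$ is a $\gamma$-isometry.

Over an algebraic closure $\Falg$, the group $H$ is a product indexed by the $F$-embeddings $\tau\colon M\to\Falg$. Conjugation by a $\gamma$-isometry is an automorphism of $H$ that permutes the factors as $\gamma$ permutes the embeddings. Hence the $\tau$-component of $g_u^{\,n}$ involves each coordinate of $u$ exactly once. If we set all coordinates but one equal to $1$, this component runs through a whole connected component of the isometry group at $\tau$, which is $\mathrm{O}_m$, $\mathrm{Sp}_m$ or $\mathrm{GL}_m$. Every connected component of these groups contains a matrix with $m$ distinct eigenvalues. (In the non-identity component of $\mathrm{O}_{2k}$, take the sum of a reflection of a plane and a generic element of $\mathrm{SO}_{2k-2}$.)

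So for each $\tau$, separability of the $\tau$-component of $g_u^{\,n}$ is a nonempty open condition on $u$. As $H$ is connected and reductive, $H(F)$ is dense in $H$ \cite[18.3]{Bo}. Some $u\in H(F)$ therefore satisfies all these conditions.
\end{proof}

\begin{lem}\label{strict}
If $W$ has a rotation $g$ such that $g^n$ is separable, then it has a rotation $g'$ with $g'^{\,n}=1$.
\end{lem}

\begin{proof}
Put $N:=g^n$ and $R:=(K\ot_F M)[N]\subset B$. Since $N^*=N^{-1}$, the algebra $R$ is stable under $*$. We have $gNg^{-1}=N$, and in the dihedral case $\ts N\ts=N^{-1}$. So $g$ and $\ts$ normalize $R$. As $N$ centralizes $R$, they define an action of $\Gamma$ on $R$, which commutes with $*$. By Galois descent, $E:=R^\Gamma$ is an \'etale $K$-algebra with
\[
R=E\ot_F M\quad\text{and}\quad R^{\Gamma_0}=E\ot_F L .
\]
Define $\nu(x):=x\,\rho(x)\cdots\rho^{n-1}(x)$ for $x\in R$. We claim that
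\begin{equation}\label{isnorm}
N=\nu(e)\quad\text{for some } e\in R^\times.
\end{equation}

The algebra $E\ot_F L$ acts faithfully on $W_L$ and is its own centralizer in $\End_{D_L}(W_L)$. So $W_L$ is a faithful module over the semisimple algebra $D\ot_K E\ot_F L$, and its endomorphism ring is commutative. It follows that every simple factor of this algebra is split, and that every simple module occurs exactly once in $W_L$.

Let $E_i$ be a field factor of $E$. We have just seen that every factor of $E_i\ot_F L$ splits $D\ot_K E_i$. The degrees of these factors over $E_i$ add up to $n$, so the index of $D\ot_K E_i$ divides $n$. It also divides $\ind D$, hence $D\ot_K E_i$ is split. Let $X$ be the direct sum of the simple modules over $D\ot_K E$, each taken once. Then every simple module over $D\ot_K E\ot_F L$ occurs exactly once in $X\ot_F L$. Therefore $W_L\cong X\ot_F L$, and $W\cong X\ot_F M$ as modules over $D\ot_K R$.

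Under this isomorphism, $1\ot\rho$ becomes a $\rho$-semilinear bijection $\rho_0$ of $W$, which need not preserve the form. It satisfies $\rho_0^n=1$ and $\rho_0x\rho_0^{-1}=\rho(x)$ for $x\in R$. The element $e:=g\rho_0^{-1}$ lies in $B$ and centralizes $R$, so $e\in R^\times$. Now $N=(e\rho_0)^n=\nu(e)$, which proves \eqref{isnorm}.

Next we replace $e$ by an isometry, using that $n$ is odd. The element $f:=e/e^*$ satisfies $ff^*=1$ and $\nu(f)=N/N^*=N^2$. In the cyclic case, choose integers $a,b$ with $an+2b=1$ and put $u:=N^af^b$. In the dihedral case, put $r:=\rho s$. This element of order $2$ normalizes $\langle\rho\rangle$ and inverts $N$, so $\nu\bigl(f/r(f)\bigr)=N^4$. Choose $a,b$ with $an+4b=1$ and put $u:=N^a\bigl(f/r(f)\bigr)^b$. Since $\nu(N)=N^n$, we have in both cases
\[
uu^*=1\quad\text{and}\quad \nu(u)=N .
\]
In the dihedral case we also have $r(u)=u^{-1}$.

Thus $g':=u^{-1}g$ is a $\rho$-isometry with $g'^{\,n}=\nu(u)^{-1}N=1$. In the dihedral case,
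\[
\ts g'\ts=s(u)^{-1}g^{-1}\quad\text{and}\quad g'^{\,-1}=\rho^{-1}(u)\,g^{-1}.
\]
These are equal because $r(u)=u^{-1}$, so $g'$ is a rotation.
\end{proof}

\begin{prop}\label{descent}
In the situation of \ref{setup}, suppose that $F$ is infinite and that $W$ has a rotation. Then $W_L$ is obtained by scalar extension from a form over $D$.
\end{prop}

\begin{proof}
By the two lemmas, there is a rotation $g$ with $g^n=1$. Together with $\ts$ in the dihedral case, it defines an action of $\Gamma$ on $W$ by semilinear isometries. The restriction to $\Gamma_0$ is the given action. By Galois descent, $W_0:=W^\Gamma$ is a form over $D$, and $W_0\ot_F L=W^{\Gamma_0}=W_L$.
\end{proof}

\section{The Witt index over extensions of odd degree}

We apply Proposition \ref{descent} to the anisotropic part of a form defined over $F$.

\begin{prop}\label{step}
Let $L/F$ be cyclic or dihedral, of odd degree prime to $\ind D$. Then every form $V$ over $D$ has the same Witt index as $V_L$.
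\end{prop}

\begin{proof}
Witt indices do not change under purely transcendental extensions, so we may assume that $F$ is infinite. We use the notation of \ref{setup}. Write $V_L=W_L\perp H_L$ with $W_L$ anisotropic and $H_L$ hyperbolic. Let $H_0$ be the hyperbolic form over $D$ of the same dimension as $H_L$. It suffices to find a form $W_0$ over $D$ with $(W_0)_L\cong W_L$. For then $V$ and $W_0\perp H_0$ become isometric over $L$, so they are isometric by the theorem of Bayer-Fluckiger and Lenstra.

We may assume that $W_L\ne0$. Over $M$ we have $V_M=W\perp H$ with $H\cong(H_0)_M$. The group $\Gamma$ acts on $V_M$ by semilinear isometries. For $\gamma\in\Gamma$ we get $V_M=\gamma W\perp\gamma H$, and $\gamma H\cong(H_0)_M$ as well. By Witt cancellation, there is an isometry $\varphi_\gamma\colon\gamma W\to W$.

In the cyclic case, $\varphi_\rho\circ\rho$ is a rotation of $W$. In the dihedral case, $t:=s\rho$ is conjugate to $s$ because $n$ is odd, say $t=\gamma s\gamma^{-1}$. Then $t$ preserves $\gamma W$, and $\tilde t:=\varphi_\gamma\circ t\circ\varphi_\gamma^{-1}$ is a $t$-isometry of $W$ with $\tilde t^{\,2}=1$. So $\ts\,\tilde t$ is a rotation. In both cases Proposition \ref{descent} provides $W_0$.
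\end{proof}

\begin{lem}\label{tower}
Let $M/F$ be a Galois extension whose group $\Gamma$ is solvable, and suppose that a Sylow $2$-subgroup $Q$ of $\Gamma$ is elementary abelian. Then $M^Q/F$ is a tower of cyclic and dihedral extensions of odd prime degree.
\end{lem}

\begin{proof}
Let $O$ be the largest normal subgroup of $\Gamma$ of odd order. The largest normal $2$-subgroup of $\Gamma/O$ contains its own centralizer \cite[Lemma 1.2.3]{HH}. Since $Q$ is abelian, this subgroup is the image of $Q$. So $OQ$ is normal in $\Gamma$, with solvable quotient of odd order, and $M^{OQ}/F$ is a tower of cyclic extensions of odd prime degree.

Refine the derived series of $O$ to a $Q$-stable series $1=O_0\lhd O_1\lhd\dots\lhd O_k=O$ in which each $O_i/O_{i-1}$ is an irreducible representation of $Q$ over a prime field. As $Q$ is elementary abelian, $O_i/O_{i-1}\cong\Z/\ell\Z$ for an odd prime $\ell$, with $Q$ acting by signs. Hence $O_iQ$ acts on the $\ell$ cosets of $O_{i-1}Q$ by maps $x\mapsto\pm x+b$. This says that $M^{O_{i-1}Q}/M^{O_iQ}$ is cyclic or dihedral of degree $\ell$.
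\end{proof}

\begin{thm}\label{main}
Let $\As$ be a central simple algebra with involution over $F$, whose center is a field. Let $L/F$ be a separable extension of odd degree, and let $\Gamma$ be the group of its Galois closure. Assume that
\begin{enumerate}
\item $\Gamma$ is solvable and its Sylow $2$-subgroups are elementary abelian, and
\item no odd prime divides both $|\Gamma|$ and the exponent of $A$.
\end{enumerate}
Then $\s$ and $\s_L$ have the same Witt index.
\end{thm}

\begin{proof}
Let $M$ be the Galois closure. Since $[L:F]$ is odd, $\Gal(M/L)$ contains a Sylow $2$-subgroup $Q$ of $\Gamma$, so $F\subset L\subset M^Q$. The index and the exponent of $A$ have the same prime factors. By (2), Proposition \ref{step} therefore applies to every step of the tower in Lemma \ref{tower}. So the Witt index over $M^Q$ equals the Witt index over $F$, and the Witt index over $L$ lies between them.
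\end{proof}

Groups of odd order are solvable \cite{FT}, and an algebra with an involution of the first kind has exponent dividing $2$. So we obtain:

\begin{cor}[Springer's Theorem for Galois and cubic extensions]\label{springer}
An anisotropic orthogonal or symplectic involution stays anisotropic over every Galois extension of odd degree and over every separable cubic extension. The same holds for a unitary involution if the degree of the extension is prime to the exponent of the algebra. \qed
\end{cor}

Proposition \ref{descent} also gives descent for isometry classes, and not only for Witt classes.

\begin{cor}
Let $F$ be infinite and let $L/F$ be Galois of odd degree prime to $\ind D$. A form over $D_L$ that is isometric to all its Galois conjugates is extended from a form over $D$, which is unique up to isometry.
\end{cor}

\begin{proof}
Uniqueness is the theorem of Bayer-Fluckiger and Lenstra. For existence we use induction on $[L:F]$. By \cite{FT}, there is a cyclic subextension $L'/F$ of prime degree. By induction the form descends to $L'$. The conjugates of the descended form become isometric over $L$, so they are isometric over $L'$. The descended form therefore has a rotation, and Proposition \ref{descent} applies.
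\end{proof}

\begin{eg}
Hypothesis (2) of Theorem \ref{main} cannot be dropped. Let $F$ be a totally imaginary number field, $K/F$ a quadratic extension, and $v$ a finite place of $F$ that splits in $K$. Let $A$ be the division $K$-algebra of degree $3$ with invariants $1/3$ and $-1/3$ at the two places over $v$, and $0$ elsewhere. It has a unitary involution $\s$, which is anisotropic. A cyclic cubic extension $L/F$ in which $v$ is inert splits $A$. So $\s_L$ is adjoint to a hermitian form of dimension $3$. Its trace form is a $6$-dimensional quadratic form over a totally imaginary number field, hence is isotropic.
\end{eg}

\section{Generalization to simple algebraic groups}

From now on $F$ has arbitrary characteristic and $G$ is an absolutely almost simple group over $F$. Let $\Delta$ be the image of the absolute Galois group of $F$ in the automorphism group of the Dynkin diagram. Let $\Sigma(G)$ consist of $2$, the primes dividing $|\Delta|$, and the following primes:
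\[
\begin{array}{c|c|c|c|c}
\text{type} & A_n & B_n,\ C_n,\ D_n & G_2,\ F_4,\ E_6,\ E_7 & E_8\\ \hline
\text{primes} & \text{divisors of } n+1 & \text{none} & 3 & 3,\ 5
\end{array}
\]

\begin{thm}\label{groups}
Let $L/F$ be a finite Galois extension whose degree is divisible by no prime in $\Sigma(G)$. Then the $L$-rank of $G$ equals its $F$-rank. Hence $G$ and $G_L$ have the same Tits index.
\end{thm}

The theorem of Bayer-Fluckiger and Lenstra is not available here. In its place we construct a torsor over the affine line and show that it is constant.

By \cite{FT}, we may assume that $L/F$ is cyclic of prime degree $p\notin\Sigma(G)$, with group $\langle\rho\rangle$. We may also assume that $G$ is simply connected, that $G_L$ is isotropic, and that $F$ is infinite, since ranks do not change under purely transcendental extensions. We fix a maximal split torus $S$ of $G_L$ and a minimal parabolic subgroup $P$ of $G_L$ with Levi subgroup $Z:=Z_G(S)$.

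\begin{para}\label{tits}
There is a finite separable extension $F_1/F$ of degree prime to $p$ that splits $G$. Indeed, $G$ becomes inner over a Galois extension of degree $|\Delta|$. Over that field the variety of Borel subgroups has a closed point of degree prime to $p$, by \cite{Ti}. As this variety is smooth, the point can be taken with separable residue field \cite[Th.~9.2]{GLL}.
\end{para}

\begin{lem}\label{tori}
There is an integer $w$ prime to $p$ that annihilates $H^1(k,T)$ for every field $k\supset F$ and every maximal torus $T$ of $G_k$.
\end{lem}

\begin{proof}
Let $\mathcal W$ be the Weyl group and $\Lambda$ the coroot lattice, which is the cocharacter lattice of $T$. The minimal splitting field $k'$ of $T$ has Galois group contained in $\mathcal W\rtimes\Delta$. So $|\mathcal W|\cdot|\Delta|$ annihilates $H^1(k,T)$, and it suffices to show that there is no $p$-torsion. The $p$-primary part embeds in $H^1(\Pi,\Lambda\ot k'^\times)$, where $\Pi$ is a Sylow $p$-subgroup of $\Gal(k'/k)$. We have $\Pi\subset\mathcal W$ because $p$ does not divide $|\Delta|$. By Shapiro's lemma and Hilbert's Theorem 90, it is enough to see that $\Lambda\ot\Z_{(p)}$ is a direct summand of a permutation module over $\Pi$.

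In type $A_n$, it is a summand of $\Z_{(p)}^{n+1}$ because $p$ does not divide $n+1$. In types $B_n$, $C_n$ and $D_n$, it equals $\Z_{(p)}^n$, and $\Pi$ is conjugate to a group of permutation matrices. In types $G_2$ and $F_4$, the group $\Pi$ is trivial. In types $E_6$, $E_7$ and $E_8$, take a subsystem of type $A_5+A_1$, $A_7$ and $A_8$ respectively. Its lattice has index $2$, $2$ and $3$ in $\Lambda$, and its Weyl group contains a Sylow $p$-subgroup of $\mathcal W$. Since $p$ divides none of $2$, $6$, $8$, $9$, we are reduced to type $A$.
\end{proof}

\begin{para}\label{steinberg}
An element of $G$ is \emph{regular} if its centralizer has dimension equal to the absolute rank of $G$. Let $\Greg$ be the open set of regular elements and $\chi\colon G\to C:=\Spec F[G]^G$ the adjoint quotient. We use the following results of Steinberg \cite[Ths.~1.2--1.5]{St}, which hold in every characteristic. The complement of $\Greg$ has codimension $3$. The map $\chi\colon\Greg\to C$ is smooth and surjective, and each geometric fiber is one conjugacy class. If $G$ is split, this map has a section. Also, since $G$ is simply connected, the centralizer of a regular semisimple element is a maximal torus.

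The map $G\times\Greg\to\Greg\times_C\Greg$ given by $(a,y)\mapsto(aya^{-1},y)$ is a surjection of smooth varieties whose fibers all have the expected dimension. So it is faithfully flat. This has two consequences. Two points of $\Greg$, with values in any scheme, that have the same image in $C$ are conjugate locally for the fppf topology. And the scheme of centralizers is flat over $\Greg$; its generic fiber is a torus, so it is commutative.
\end{para}

For an $F$-algebra $R$ and $g\in G(L\ot_F R)$, put $N(g):=g\,\rho(g)\cdots\rho^{p-1}(g)$. Then
\begin{equation}\label{conj}
g\,\rho(N(g))\,g^{-1}=N(g).
\end{equation}
This norm plays the role of $g^n$ in \S1. Let $x$ be an indeterminate.

\begin{lem}\label{path}
There is a $g\in G(L[x])$ with the following properties, where $N:=N(g)$.
\begin{enumerate}
\item $g(0)$ lies in $G(F)$, and $N(0)=g(0)^p$ is regular semisimple.
\item $\Int(g(1))\circ\rho$ stabilizes $P$ and $S$, and $N(1)$ is a regular semisimple element of $G$ lying in $Z(L)$.
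\item $N$ is regular at every geometric point of $\A^1_L$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $U$ and $U^-$ be the unipotent radicals of $P$ and of the opposite parabolic subgroup containing $Z$. Let $G^+$ be the subgroup generated by $U(L)$ and $U^-(L)$. It is normal in $G(L)$, and $G(L)=G^+Z(L)$ \cite[\S6]{BT}. So $G^+$ acts transitively on the pairs formed by a minimal parabolic subgroup of $G_L$ and a maximal split torus in it.

As varieties, $U$ and $U^-$ are affine spaces, and we put the origin at $1$. So every element of $G^+$ has the form $u(1)$ for some $u\in G(L[x])$ with $u(0)=1$. Moreover $U$ and $U^-$ generate $G_L$, so the product map $(U\times U^-)^k\to G_L$ is dominant for some $k$. Its Weil restriction is a dominant map
\[
\mu\colon Y\to R_{L/F}(G_L),
\]
where $Y$ is a vector space over $F$, $\mu(0)=1$, and $\mu(Y(F))\subset G^+$.

We first arrange (1) and (2). Since $G(F)$ is dense in $G$, there is a $t\in G(F)$ such that $t^p$ is regular semisimple. By transitivity, there is a $g_1\in tG^+$ such that $\theta:=\Int(g_1)\circ\rho$ stabilizes $P$ and $S$. Then $\theta^p=\Int(N(g_1))$ also stabilizes them, so $N(g_1)\in Z(L)$. For $z\in Z(L)$ we have
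\[
N(zg_1)=z\,\theta(z)\cdots\theta^{p-1}(z)\,N(g_1).
\]
Over $\Falg$, each component of the right side involves each of the $p$ coordinates of $z\in R_{L/F}(Z)$ exactly once, and so runs through all of $Z$. The group $Z$ contains a maximal torus of $G$. Hence $N(zg_1)$ is regular semisimple in $G$ for $z$ in a dense open subset of $R_{L/F}(Z)$.

Composing $\mu$ with the projection of the big cell $U^-ZU$ onto $Z$ gives a dominant rational map $Y\dashrightarrow R_{L/F}(Z)$, which sends $F$-points into $Z(L)\cap G^+$. So the open subset just found contains some $z\in G^+$. We have $zg_1\in tG^+$, hence there is a $\gamma\in G(L[x])$ with $\gamma(0)=t$ and $\gamma(1)=zg_1$. It satisfies (1) and (2).

To obtain (3), we move $\gamma$ without changing its values at $0$ and $1$. Let $\mathcal N\subset R_{L/F}(G_L)$ be the closed set of elements whose norm is not regular. Over $\Falg$, the components of the norm are the product map $G^p\to G$ and its cyclic permutations. So $\mathcal N$ has codimension $\ge2$ by \ref{steinberg}. For $v=(v_1,v_2)\in Y^2$ put
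\[
g_v(x):=\gamma(x)\;\mu\bigl(x(x-1)v_1\bigr)\;\mu\bigl(x(x-1)v_2\bigr).
\]
Let $Y_0\subset Y$ be a dense open set on which $\mu$ is flat, and fix $a\in\Falg\setminus\{0,1\}$. Consider the set of $v$ with $g_v(a)\in\mathcal N$. Its part where $a(a-1)v_1\in Y_0$ has codimension $\ge2$, as one sees by fixing $v_2$ and using flatness. The same holds with $v_1$ and $v_2$ exchanged. What remains lies in a product of two proper closed subsets of $Y$. So the whole set has codimension $\ge2$ in $Y^2$. For $a=0,1$ it is empty. As $a$ varies, these sets therefore sweep out a constructible subset of $Y^2$ that is not dense. Any $v\in Y^2(F)$ outside its closure gives the required $g=g_v$.
\end{proof}

\begin{proof}[Proof of Th.~\ref{groups}]
Take $g$ and $N$ as in Lemma \ref{path}. By \eqref{conj}, the point $c:=\chi(N)\in C(L[x])$ is fixed by $\rho$, so it lies in $C(F[x])$. Let $\cX$ be the stack over $\A^1_F$ of pairs $(\cP,y)$, where $\cP$ is a $G$-torsor and $y$ is a section of $\cP\times^G\Greg$ with $\chi(y)=c$. Here $G$ acts on $\Greg$ by conjugation.

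By \ref{steinberg}, $\cX$ is an fppf gerbe with commutative automorphism groups. So it is banded by a flat commutative group scheme $J$ over $\A^1_F$, and it has a class in $H^2(\A^1_F,J)$ that vanishes exactly when $\cX$ has a global object. Over any base where $\cX$ has an object, the isomorphism classes of objects form a principal homogeneous space under $H^1$ of $J$ \cite[Ch.~IV]{Giraud}. We write this action additively. All cohomology is fppf, and we use corestriction only along finite \'etale maps.

Over $\A^1_L$, the trivial torsor together with $N$ is an object $o$ of $\cX$. By \eqref{conj}, $g$ defines an isomorphism $\rho^*o\cong o$. It follows that $J_L$ is the centralizer of $N$, with descent datum $\Int(g)\circ\rho$. Over $\A^1_{F_1}$, with $F_1$ as in \ref{tits}, Steinberg's section gives another object. So the class of $\cX$ is annihilated by the coprime integers $p$ and $[F_1:F]$, and $\cX$ has an object $o'$ over $\A^1_F$.

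Put $\delta:=o-o'_L\in H^1(\A^1_L,J)$. This class is fixed by $\rho$, so $(\cores_{L/F}\delta)_L=p\delta$. Choose an integer $a$ with $ap\equiv1\bmod w$, where $w$ is as in Lemma \ref{tori}, and put
\[
(\cP,y):=o'+a\cores_{L/F}\delta .
\]
This is an object of $\cX$ over $\A^1_F$. We examine it at three points.

\smallskip
\emph{The point $x=0$.} The trivial torsor together with $g(0)^p\in G(F)$ is an object $o_0$ over $F$, and $o(0)=(o_0)_L$. In particular, the fiber $J_0$ is isomorphic to a maximal torus of $G$. Put $\eta:=o_0-o'(0)\in H^1(F,J_0)$. Then $\delta(0)=\eta_L$, and Lemma \ref{tori} gives
\[
(\cP,y)(0)=o'(0)+ap\,\eta=o'(0)+\eta=o_0 .
\]
So the torsor $\cP(0)$ is trivial.

\smallskip
\emph{The generic point of $\A^1_L$.} Here $N$ is regular semisimple, because it is so at $0$. So $J$ is a maximal torus of $G_{L(x)}$, and Lemma \ref{tori} gives
\[
(\cP,y)_{L(x)}=o'+ap\,\delta=o'+\delta=o .
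\]
Hence $\cP$ is trivial over $L(x)$. Over a separable closure $\Fsep$, the group $G$ is split, and a generically trivial $G$-torsor on the affine line reduces to a Borel subgroup and so is trivial. The theorem of Raghunathan and Ramanathan \cite{RR} states that a torsor on $\A^1_F$ under a connected reductive $F$-group is constant if it becomes trivial on $\A^1_{\Fsep}$. So $\cP$ is constant. Since $\cP(0)$ is trivial, $\cP$ is trivial.

\smallskip
\emph{The point $x=1$.} Since $\cP(1)$ is trivial, $J_1$ is isomorphic to the centralizer of an element of $G(F)$, so it embeds in $G$. On the other hand, $(J_1)_L$ is the centralizer of $N(1)$. By Lemma \ref{path}(2), this is a torus containing $S$, and its descent datum $\theta:=\Int(g(1))\circ\rho$ stabilizes $S$.

We claim that $\theta$ acts trivially on the cocharacters of $S$. The order of this action divides $p$, because $\theta^p=\Int(N(1))$. Now lift $\rho$ to $\tilde\rho\in\Gal(\Fsep/F)$. Over $\Fsep$, choose a maximal torus $T\subset Z$ and a Borel subgroup of $G$ containing $T$ and contained in $P$. Such pairs are all conjugate under $Z(\Fsep)$. So for some $z\in Z(\Fsep)$, the map $\Int(z\,g(1))\circ\tilde\rho$ stabilizes the chosen pair. It acts on the cocharacters of $T$ through the image of $\tilde\rho$ in $\Delta$, and on those of $S$ as $\theta$ does. Hence the order of the action of $\theta$ also divides $|\Delta|$, and the claim follows.

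Thus $S$ descends to a split $F$-torus in $J_1$, and so $G$ contains a split torus of dimension $\dim S$. This proves that the two ranks are equal. A maximal split torus of $G$ therefore remains maximal split over $L$. The Galois groups of $F$ and $L$ have the same image $\Delta$, since $p$ does not divide $|\Delta|$. So the Tits indices agree.
\end{proof}

\begin{rmk}
Applied to groups of types $C$ and $D$ in characteristic $2$, Theorem \ref{groups} extends the Galois case of Corollary \ref{springer} to symplectic involutions and quadratic pairs. In characteristic $\ne2$ it gives a second proof of that case for involutions of the first kind, independent of \cite{BL}.
\end{rmk}

\begin{rmk}\label{open}
Springer's theorem for involutions is not proved here for every extension of odd degree. The smallest separable extensions not covered by Theorem \ref{main} have degree $5$ and a Galois closure of degree $20$, $60$ or $120$. The proof in \S1 depends on the obstruction to descent being a single isometry, whose centralizer can be made commutative. For these three groups one meets several isometries, which need not commute. In particular, we do not obtain that an anisotropic orthogonal involution stays anisotropic over the function field of the Severi-Brauer variety, which by \cite{Ka} is equivalent to the general orthogonal case.
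\end{rmk}

\begin{thebibliography}{KMRT}

\bibitem[ABGV]{ABGV} A.~Auel, E.~Brussel, S.~Garibaldi, and U.~Vishne, \emph{Open problems on central simple algebras}, Transform. Groups \textbf{16} (2011), 219--264.

\bibitem[BL]{BL} E.~Bayer-Fluckiger and H.~W. Lenstra, Jr., \emph{Forms in odd degree extensions and self-dual normal bases}, Amer. J. Math. \textbf{112} (1990), 359--373.

\bibitem[BQ]{BQ} J.~Black and A.~Qu\'eguiner-Mathieu, \emph{Involutions, odd degree extensions and generic splitting}, Enseign. Math. \textbf{60} (2014), 377--395.

\bibitem[Bo]{Bo} A.~Borel, \emph{Linear algebraic groups}, second ed., Springer, 1991.

\bibitem[BT]{BT} A.~Borel and J.~Tits, \emph{Homomorphismes ``abstraits'' de groupes alg\'ebriques simples}, Ann. of Math. \textbf{97} (1973), 499--571.

\bibitem[FT]{FT} W.~Feit and J.~G. Thompson, \emph{Solvability of groups of odd order}, Pacific J. Math. \textbf{13} (1963), 775--1029.

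\bibitem[GLL]{GLL} O.~Gabber, Q.~Liu, and D.~Lorenzini, \emph{The index of an algebraic variety}, Invent. Math. \textbf{192} (2013), 567--626.

\bibitem[GQ]{GQ} S.~Garibaldi and A.~Qu\'eguiner-Mathieu, \emph{Pfister's theorem for orthogonal involutions of degree 12}, Proc. Amer. Math. Soc. \textbf{137} (2009), 1215--1222.

\bibitem[Gil]{Gi} P.~Gille, \emph{Groupes alg\'ebriques semi-simples en dimension cohomologique $\le 2$}, Lecture Notes in Math., vol. 2238, Springer, 2019.

\bibitem[Gir]{Giraud} J.~Giraud, \emph{Cohomologie non ab\'elienne}, Springer, 1971.

\bibitem[HH]{HH} P.~Hall and G.~Higman, \emph{On the $p$-length of $p$-soluble groups and reduction theorems for Burnside's problem}, Proc. London Math. Soc. (3) \textbf{6} (1956), 1--42.

\bibitem[Ka]{Ka} N.~A. Karpenko, \emph{Isotropy of orthogonal involutions}, with an appendix by J.-P. Tignol, Amer. J. Math. \textbf{135} (2013), 1--15.

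\bibitem[KZ]{KZ} N.~A. Karpenko and M.~Zhykhovich, \emph{Isotropy of unitary involutions}, Acta Math. \textbf{211} (2013), 227--253.

\bibitem[Kn]{Knus} M.-A. Knus, \emph{Quadratic and hermitian forms over rings}, Springer, 1991.

\bibitem[KMRT]{KMRT} M.-A. Knus, A.~Merkurjev, M.~Rost, and J.-P. Tignol, \emph{The book of involutions}, Amer. Math. Soc., 1998.

\bibitem[Ko]{Ko} R.~E. Kottwitz, \emph{Rational conjugacy classes in reductive groups}, Duke Math. J. \textbf{49} (1982), 785--806.

\bibitem[Ng]{Ngo} B.~C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES \textbf{111} (2010), 1--169.

\bibitem[Pa]{Pa} R.~Parimala, \emph{Homogeneous varieties---zero-cycles of degree one versus rational points}, Asian J. Math. \textbf{9} (2005), 251--256.

\bibitem[PSS]{PSS} R.~Parimala, R.~Sridharan, and V.~Suresh, \emph{Hermitian analogue of a theorem of Springer}, J. Algebra \textbf{243} (2001), 780--789.

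\bibitem[RR]{RR} M.~S. Raghunathan and A.~Ramanathan, \emph{Principal bundles on the affine line}, Proc. Indian Acad. Sci. Math. Sci. \textbf{93} (1984), 137--145.

\bibitem[Sp]{Sp} T.~A. Springer, \emph{Sur les formes quadratiques d'indice z\'ero}, C. R. Acad. Sci. Paris \textbf{234} (1952), 1517--1519.

\bibitem[St]{St} R.~Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES \textbf{25} (1965), 49--80.

\bibitem[Ti]{Ti} J.~Tits, \emph{Sur les degr\'es des extensions de corps d\'eployant les groupes alg\'ebriques simples}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{315} (1992), 1131--1138.

\end{thebibliography}

\end{document}
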